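# Central Derivatives of Canonical Hecke L-functions of CM Fields

Claude

*Autonomous unpublished manuscript*

Let $K$ be a CM field of degree $2g$, with maximal real subfield $F$, and let $\Phi$ be a CM type of $K$. Write $D_K$ and $D_F$ for the absolute values of the discriminants, so that $Q=D_K/D_F^2$ is the norm of the relative discriminant. Put $\alpha^\Phi=\prod_{\sigma\in\Phi}\sigma(\alpha)$. Following Rohrlich [Ro1, Ro2], we call a Hecke character $\chi$ of $K$ with conductor $\mathfrak f$ *canonical* when

$$\chi(\bar{\mathfrak a})=\overline{\chi(\mathfrak a)}\quad\text{for all ideals $\mathfrak a$ prime to }\mathfrak f,\tag{1.1}$$
$$\chi(\alpha\mathcal O_K)=\pm\alpha^\Phi\quad\text{for all $\alpha$ prime to }\mathfrak f,\tag{1.2}$$
$$\text{every prime factor of $\mathfrak f$ is ramified over }F.\tag{1.3}$$

Its L-function has a functional equation under $s\mapsto 2-s$, with sign $W(\chi)=\pm1$. For instance, if $Q$ is odd and large, each CM type carries $h_K/h_F$ canonical characters, and their sign is $-1$ exactly when $Q\equiv\pm3\pmod 8$.

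For $F=\mathbb Q$, the order of vanishing at $s=1$ is as small as the sign permits, by Montgomery–Rohrlich [MR] and Miller–Yang [MiY]. For other $F$, earlier work keeps $F$ fixed and reaches a small part of the family. Masri and Yang [MaY] treated central values; see also [BT] for Rankin–Selberg families. The best result on derivatives known to us is due to L. Yang [Ya, Theorem C]. Among roughly $Q^{1/2}$ characters it finds $\gg_{F,\varepsilon}Q^{(1-2\vartheta)/12-\varepsilon}$ with non-zero derivative, where $\vartheta\le 7/64$. We prove non-vanishing for every character, and we let $F$ vary.

**Theorem 1.1.** *For each $g$ there is an effectively computable number $c=c(g)$ with the following property. Let $K$ be a CM field of degree $2g$ such that*

*(a) $Q\ge(\log D_K)^c$, and*

*(b) some prime $p>3$ divides $D_K$ exactly once, or $K$ is quartic and not biquadratic.*

*Then $L'(1,\chi)\ne0$ for every canonical Hecke character $\chi$ of $K$ with $W(\chi)=-1$.*

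Condition (a) allows $D_F$ to be exponentially large in a power of $Q$. No hypothesis on zeros of L-functions is used. Condition (b) serves only to pass from one character to all of them: the underlying asymptotic formula, Theorem 2.2, does not need it. Theorem 2.3 covers small quadratic twists. Our method does not reach fields that fail (a), such as those unramified over $F$ at all finite places.

When $Q$ is a prime not dividing $D_F$, the canonical characters of $K$ form a single Galois orbit. For odd $g$ this orbit determines an abelian variety $A_K$ over $F$, up to isogeny. For $K=\mathbb Q(\sqrt{-p})$ it is the restriction of scalars of Gross's curve $A(p)$ [Gro].

**Corollary 1.2.** *Suppose that $Q=p\equiv3\pmod 8$ is prime, $p\nmid D_F$, and $p\ge(\log D_K)^c$. Then*
$$\operatorname{rank}_{\mathbb Z}A_K(F)=\dim A_K=2^{g-1}h_K/h_F,$$
*and the Shafarevich–Tate group of $A_K$ over $F$ is finite.*

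Section 2 reduces the theorem to two estimates and a statement about Galois conjugates. Sections 3 and 4 contain the main tool, a Burgess bound on average over ideal lattices that loses no power of $D_F$. The two estimates are proved in Sections 5 and 6, and the Galois statement in Section 7. Section 8 treats abelian varieties.

## 2. Notation and Plan of the Proof

Throughout,
$$\mathcal L=\log D_K,\qquad k=160g^2,\qquad \delta=\frac1{16k^2}.$$
Implied constants are effective and depend only on $g$. We assume that $Q$ exceeds a suitable constant depending on $g$. Since $\mathcal L\ge\log 3>1$, this follows from (a) when $c$ is large. At most $g$ primes of $F$ lie over each rational prime. So a constant raised to the number of prime factors of an ideal $\mathfrak n$ of $F$ is $N\mathfrak n^{o(1)}$, uniformly in $F$.

Let $\eta$ be the quadratic character of $K/F$ and $\mathfrak d$ its conductor. The odd part of $\mathfrak d$ is squarefree and its even part divides $8$, so some odd prime ramifies. For $\alpha\in K^\times$ we have:

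$$\text{if }(\alpha)=(\bar\alpha)\text{ then }\bar\alpha=\pm\alpha;\qquad\text{if $(\alpha)$ comes from $F$ then }\alpha\in F.\tag{2.1}$$

Indeed $\zeta=\alpha/\bar\alpha$ is a root of unity, and $\zeta\neq\pm1$ would give $Q\le|N(\zeta-\bar\zeta)|\le4^g$. If $\bar\alpha=-\alpha$, then $\alpha$ has odd valuation at every odd ramified prime. By (2.1), all units of $K$ are real, and $\mathrm{Cl}(F)$ injects into $\mathrm{Cl}(K)$.

Let $\chi$ satisfy (1.1) and (1.2). Put $\chi_0=\chi/N^{1/2}$, and write $\chi(\alpha\mathcal O_K)=\epsilon(\alpha)\alpha^\Phi$ with $\epsilon$ a quadratic character modulo $\mathfrak f=\bar{\mathfrak f}$. Characters are extended by zero in the usual way. The restriction of $\chi_0$ to ideals of $F$ is trivial on norms from $K$ and ramified at infinity. Hence
$$\chi(\mathfrak n\mathcal O_K)=\eta(\mathfrak n)N\mathfrak n\qquad(\mathfrak n\text{ prime to }\mathfrak f).\tag{2.2}$$
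In particular every ramified prime divides $\mathfrak f$. As $\epsilon$ is quadratic, $\mathfrak f=\mathfrak D\mathfrak m$, where $\mathfrak D$ is the product of the odd primes of $K$ ramified over $F$ and $\mathfrak m$ is prime to $\mathfrak D$. Set
$$M=N\mathfrak m,\qquad B=(D_KN\mathfrak f)^{1/2}\asymp D_FQM^{1/2}.$$
If $\chi$ is canonical, then $\mathfrak m\mid 8$.

### Example: odd $Q$

Here a canonical character has $\mathfrak f=\mathfrak D$, and $\epsilon$ is the Jacobi symbol of $\mathcal O_K/\mathfrak D=\mathcal O_F/\mathfrak d$. By (2.1), this choice of $\epsilon$ and the formula (2.2) define a character of the group generated by principal ideals and ideals of $F$. Its $h_K/h_F$ extensions are the canonical characters of type $\Phi$. The Gauss sums for $W(\chi)$ and for $W(\eta)=1$ can be taken over the same elements of $F$, and they differ only because the trace from $K$ to $F$ doubles these elements. Thus $W(\chi)=\left(\frac2Q\right)$; compare [Ro2].

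### The average

From now on $W(\chi)=-1$. Let $\mathcal A\subset\mathrm{Cl}(K)$ be the group of classes containing an ideal fixed by conjugation, and let $\mathcal G$ be the group of characters of $\mathrm{Cl}(K)/\mathcal A$. For $\phi\in\mathcal G$, the character $\chi\phi$ again satisfies (1.1) and (1.2). It also has sign $-1$, since $\phi$ is trivial on $\mathfrak f$ and on the different of $K$.

**Proposition 2.1.** *Assume (b). If $L'(1,\chi\phi)\neq0$ for one $\phi\in\mathcal G$, then this holds for all $\phi\in\mathcal G$.*

Put $G(s)=\big((2\pi)^{-s}\Gamma(1+s)\big)^g$. The entire function $B^sG(s)L(1+s,\chi\phi)$ is odd, so
$$\frac12L'(1,\chi\phi)=\frac1{2\pi i}\int_{(1)}B^sG(s)L(1+s,\chi\phi)\frac{ds}{s^2}.$$
Averaging over $\mathcal G$ retains the ideals whose class lies in $\mathcal A$. As in the work of Rohrlich and of Miller–Yang [MiY, §2], we write
$$\frac1{2|\mathcal G|}\sum_{\phi\in\mathcal G}L'(1,\chi\phi)=R+C,\tag{2.3}$$
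where $R$ comes from the ideals with $\mathfrak a=\bar{\mathfrak a}$ and $C$ from the others.

To describe the main term, let
$$\Lambda(z)=(D_FQ)^{z/2}\Big(\pi^{-\frac{z+1}2}\Gamma\big(\tfrac{z+1}2\big)\Big)^gL(z,\eta)=\Lambda(1-z),\qquad \ell=\frac{\Lambda'}{\Lambda}(1).$$
Let $E(z)=\prod(1-\eta(\mathfrak p)N\mathfrak p^{-z})$, the product being over the primes of $F$ below $\mathfrak m$. Put $B_0=B/(2^gD_FQ)\asymp M^{1/2}$ and
$$P=E(1)L(1,\eta)\Big(2\ell+\log B_0+2\frac{E'}{E}(1)\Big).$$

**Theorem 2.2.** *Let $K$ be any CM field of degree $2g$ with $Q$ sufficiently large in terms of $g$. Let $\chi$ satisfy (1.1) and (1.2), with $W(\chi)=-1$ and $N\mathfrak f\le Q^{1+\delta}$. Then*
$$\frac1{|\mathcal G|}\sum_{\phi\in\mathcal G}L'(1,\chi\phi)=2P+O\big(Q^{-\delta}\mathcal L^{2g+2}\big),\qquad\text{and}\qquad P\gg\mathcal L^{-g}.$$

This follows from (2.3) and Propositions 5.1 and 6.1.

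### Proof of Theorem 1.1

A canonical character has $N\mathfrak f\ll Q$, so Theorem 2.2 applies. If $c$ is large, (a) makes $Q^\delta/\mathcal L^{3g+2}$ exceed any prescribed constant. The average is then positive, so some $L'(1,\chi\phi)$ is non-zero. Proposition 2.1 gives $L'(1,\chi)\ne0$. ∎

### Twists

This argument used (1.3) only to bound the conductor. It therefore proves the following statement, which includes the twists of canonical characters by quadratic characters of $F$ with conductor of norm at most $Q^{\delta/3}$.

**Theorem 2.3.** *Assume (a) and (b). Then $L'(1,\chi)\neq0$ for every $\chi$ satisfying (1.1) and (1.2) with $W(\chi)=-1$ and $N\mathfrak f\le Q^{1+\delta}$.*

**Remarks.** Trivial estimates for $R-P$ and $C$ save no power of $Q$ or $D_F$ against $P$. Over $\mathbb Q$, Miller and Yang prevail by computing constants. Over a fixed field one can use subconvexity, as in [Ya]. In the range (a), any loss of a power of $D_F$ is fatal. We avoid such a loss by writing both terms as integrals over the ideal lattices of $F$. Most of these lattices are well shaped, and on them a character sum can be estimated with constants depending only on $g$.

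The amplification in Section 4 is that of Burgess [Bu], with the shifts Chang [Ch] used for boxes and progressions in finite fields. Bounding multiplicative energy through successive minima is an idea of Konyagin [Ko], developed in [Ke] and [AS]. We need a version for all the rings $\mathcal O_F/\mathfrak q$, and we prove it in full.

## 3. The Trivial Bound for Ideal Lattices

Let $\mathcal X$ be the group of pairs $x=(\mathfrak b,y)$, where $\mathfrak b$ is a fractional ideal of $F$ and $y\in\mathbb R_{>0}^g$, modulo $(\mathfrak b,y)\sim(a\mathfrak b,y/|a|)$ for $a\in F^\times$. Here $F\subset\mathbb R^g$ and operations are coordinatewise. Counting measure and $\prod dy_j/y_j$ induce a Haar measure $dx$. Put $\|x\|=N\mathfrak b\prod y_j$.

The lattice $\Omega_x=y\mathfrak b\subset\mathbb R^g$ is defined up to sign changes of the coordinates. The reciprocal of its covolume is
$$Z(x)=D_F^{-1/2}\|x\|^{-1}.$$
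We call $\mathcal X(Y)=\{x:Y<Z(x)\le2Y\}$ a *shell*. Translates of shells are shells, and each has volume $\asymp h_FR_F\ll D_F^{1/2}\mathcal L^{g-1}$, where $R_F$ is the regulator.

Let $\Omega_x^0=Z(x)^{1/g}\Omega_x$, a lattice of covolume one. Let $T(x)$ be the least $T\geq1$ such that neither $\Omega^0_x$ nor its dual has a non-zero vector shorter than $1/T$. Put
$$J=D_F^{1/2}\mathcal L^{2g}.$$
The next lemma is an elementary form of the familiar bound for the mass of torus orbits in the cusp; compare [ELMV].

**Lemma 3.1.** *We have $T(x)^g\le2D_F^{1/2}$ and $\int_{\mathcal X(Y)}T(x)^g\,dx\ll J$.*

**Proof:** The function $T$ is unchanged when $y$ is multiplied by a scalar. Passage to the dual lattice is inversion in $\mathcal X$ followed by a translation, so it preserves measure. It therefore suffices to study the $x\in\mathcal X(1)$ for which $\Omega_x$ has a non-zero vector of length at most $1/T_0$, where $T_0\ge1$.

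Such an $x$ has a representative $(\mathfrak n^{-1},y)$ with $\mathfrak n$ integral, all $y_j\le1/T_0$, and $\prod y_j=N\mathfrak n/(Z(x)D_F^{1/2})$. Hence $N\mathfrak n\le2D_F^{1/2}T_0^{-g}$, which proves the first assertion. There are $\ll D_F^{1/2}T_0^{-g}\mathcal L^{g-1}$ such ideals, because the coefficients of $\zeta_F$ are at most those of $\zeta^g$. For each of them, the $y_j$ lie in $[\frac12D_F^{-1/2},1]$ and their product lies in a dyadic interval. This region has measure $\ll\mathcal L^{g-1}$. Now multiply by $T_0^g$ and sum over the $O(\mathcal L)$ dyadic values of $T_0$. The set where $T=1$ is covered by the bound for the volume of a shell. ∎

We use two standard facts from the geometry of numbers. If a lattice of rank $n$ has successive minima $\lambda_1\le\dots\le\lambda_n$, then its number of points of length at most $r$ is
$$\asymp_n\ \prod_i\max(1,r/\lambda_i),\tag{3.1}$$
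and it is also
$$v_nr^n/\mathrm{covol}+O_n\big((1+r/\lambda_1)^{n-1}\big),\tag{3.2}$$
where $v_n$ is the volume of the unit ball. Define
$$\Theta(x)=\sum_{0\neq u\in\Omega_x}e^{-|u|^2},\qquad \psi(Y)=\min(1,YD_F).$$

**Lemma 3.2.** *Write $Z=Z(x)$ and $T=T(x)$. Then*
$$\Theta(x)\ll Z+Z^{1-1/g}T^{g/2}\qquad(Z\ge1),\tag{3.3}$$
*and for all $Y>0$,*
$$\int_{\mathcal X(Y)}\Theta(x)^2\,dx\ll JY(1+Y)\psi(Y).\tag{3.4}$$

**Proof:** The minima of $\Omega_x^0$ satisfy $1/T\le\lambda_i\ll T$ by transference, and $\prod\lambda_i\asymp1$. Thus $(\lambda_1\cdots\lambda_j)^{-1}\ll T^{\min(j,g-j)}$. Let $n(r)$ count the non-zero points of $\Omega_x^0$ of length at most $r$. It vanishes for $rT<1$, and (3.1) gives
$$n(r)\ll\max_{1\le j\le g}r^jT^{\min(j,g-j)}.$$
Hence $n(r)\ll r^g+r^{g-1}T^{g/2}$ for $r\ge1$, and $n(r)\ll(rT)^{g/2}$ for $r\le1$.

Now $\Theta(x)\le\sum_{m\ge1}e^{-(m-1)^2}n(mZ^{1/g})$, which gives (3.3). Only the terms with $m^gZT^g\ge1$ are non-zero, so for every $Z$,
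$$\Theta(x)\ll(ZT^g)^{1/2}(1+Z)^{1/2}\min(1,ZT^g).$$
Squaring and applying Lemma 3.1 gives (3.4). ∎

## 4. A Burgess Bound Uniform in the Field

Let $\mathfrak q$ be an odd squarefree ideal of $F$ whose norm $q$ is large in terms of $g$. Put
$$U=q^{1/k},\qquad H_0=q^{1/(2g)}=U^{80g}.$$
Let $\mathfrak c$ be an integral ideal prime to $\mathfrak q$ with $N\mathfrak c\le U$.

For an ideal lattice $\Omega$, an isomorphism $\Omega/\mathfrak q\Omega\simeq\mathcal O_F/\mathfrak q$ of $\mathcal O_F$-modules transports the Jacobi symbol to a function $\big(\frac u{\mathfrak q}\big)$ on $\Omega$, well defined up to an overall sign. In this section $\xi$ denotes a function on $\Omega/\mathfrak c\Omega$ with $|\xi|\le1$, and $w$ a $C^1$ function on $\mathbb R^g$ with $|w(u)|+|\nabla w(u)|\le e^{-|u|^2}$. Define
$$S(x)=S_{\mathfrak q,\mathfrak c}(x)=\sup_{\xi,w}\Big|\sum_{u\in\Omega_x}\Big(\frac u{\mathfrak q}\Big)\xi(u)w(u)\Big|.$$
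The term $u=0$ vanishes, so $S\le\Theta$.

**Proposition 4.1.** *For $0<Y\le q^{1/2+8\delta}$,*
$$\int_{\mathcal X(Y)}S(x)^2\,dx\ll JYq^{1/2-8\delta}\psi(Y).$$

The proof needs a bound for complete sums and a bound on a single lattice.

**Lemma 4.2.** *Let $n_0=\lfloor U\rfloor$ and $f(z)=n_0^{-1}\sum_{a=1}^{n_0}\big(\frac{z+a}{\mathfrak q}\big)$. Then $\sum_{z\bmod\mathfrak q}f(z)^{2k}\ll q^{1/2}U$.*

**Proof:** The sum is the average, over $\mathbf a\in\{1,\dots,n_0\}^{2k}$, of the complete sum of the Jacobi symbol of $\prod_i(z+a_i)$. Let $n(\mathbf a)$ be the product of the rational primes $p\mid q$ for which the $a_i$ can be grouped into pairs congruent modulo $p$. By the Chinese remainder theorem and Weil's bound, the complete sum is at most $q^{1/2+o(1)}n(\mathbf a)^{g/2}$ in absolute value. It is also at most $q$.

Let $n\le n_0$ be a squarefree divisor of $q$. A choice of pairing for each $p\mid n$ confines $\mathbf a$ to $n^k$ classes modulo $n$. So $n\mid n(\mathbf a)$ for a proportion at most $q^{o(1)}n^{-k}$ of the tuples. Since $k\geq g/2$, the tuples with $n(\mathbf a)\le n_0$ contribute at most $q^{1/2+o(1)}$.

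Suppose that $n(\mathbf a)>n_0$. The $a_i$ fall into equal pairs for a proportion $O(U^{-k})$ of the tuples. Otherwise all prime factors of $n(\mathbf a)$ are less than $n_0$, so $n(\mathbf a)$ has a divisor in $(\sqrt{n_0},n_0]$. This occurs for a proportion at most $q^{o(1)}U^{-k/2}=q^{-1/2+o(1)}$. The trivial bound $q$ suffices in both cases. ∎

**Lemma 4.3.** *Let $\Omega$ be an ideal lattice of covolume one such that*
$$|b|\ge N\mathfrak e^{1/g}/U\qquad\text{for all }\mathfrak e\mid\mathfrak q\text{ and }0\ne b\in\mathfrak e\Omega.\tag{4.1}$$
*If $H_0/U\le H\le H_0U$, then*
$$\Sigma:=\sum_{u\in\Omega}\Big(\frac u{\mathfrak q}\Big)\xi(u)w(u/H)\ll H^gU^{-1/(2k)}.$$

**Proof:** By (3.2) and the case $\mathfrak e=\mathcal O_F$ of (4.1), the lattice $\Omega$ has $O(r^g)$ points of length at most $r$ whenever $r\ge U^g$.

*Shifting.* Let $\mathcal B$ be the set of $b\in\mathfrak c\Omega$ with $|b|\le H/U^2$ that generate $\Omega/\mathfrak q\Omega$. Inclusion–exclusion over the lattices $\mathfrak{ce}\Omega$ and (3.2) give
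$$|\mathcal B|=\frac{v_gH^g}{U^{2g}N\mathfrak c}\prod_{\mathfrak p\mid\mathfrak q}\Big(1-\frac1{N\mathfrak p}\Big)+O(UH^{g-1})\gg H^gU^{-2g-2}.\tag{4.2}$$
For $b\in\mathcal B$ and an integer $1\le a\le n_0$, replace $u$ by $u+ab$ in $\Sigma$. This leaves $\xi(u)$ unchanged. Since $|ab|\le H/U$, it changes $w(u/H)$ by $O(U^{-1}e^{-|u/H|^2/2})$. These changes, and the terms with $|u|>HU$, contribute $O(H^g/U)$. If $u\equiv zb\pmod{\mathfrak q\Omega}$, the symbol of $u+ab$ is the product of those of $b$ and $z+a$. Averaging over $a$ and $b$, we obtain
$$|\Sigma|\le\frac1{|\mathcal B|}\sum_{z\bmod\mathfrak q}\nu(z)|f(z)|+O(H^g/U),\qquad\nu(z)=\sum_{\substack{|u|\le HU,\ b\in\mathcal B\\u\equiv zb}}e^{-|u/H|^2}.$$
As $\sum\nu(z)\ll H^g|\mathcal B|$, Hölder's inequality yields
$$\Sigma\ll H^g\left(\frac{\sum\nu(z)^2\cdot\sum f(z)^{2k}}{(H^g|\mathcal B|)^2}\right)^{1/(2k)}+\frac{H^g}U.\tag{4.3}$$

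*The energy.* Put $r_1=H_0U^2$, $r_2=H_0^2/(3U)$ and $V=H_0^{1/4}=U^{20g}$. Consider the lattice
$$\{(u,b)\in\Omega^2:u\equiv zb\ (\mathrm{mod}\ \mathfrak q\Omega)\}$$
with the norm $\max(|u|,|b|)$. Let $\mu_1\le\dots\le\mu_{2g}$ be its minima, and $n_z(r)$ its number of points of norm at most $r$. Then $\nu(z)\le n_z(r_1)$. By (4.1), non-zero vectors of $\mathfrak q\Omega$ are longer than $2r_2$. So for a point of norm at most $r_2$, the coordinate $b$ determines $u$. Therefore
$$n_z(r_1)\ll r_1^g,\qquad n_z(r_2)\ll r_2^g.$$

If $\mu_{g+1}\le r_1$, then (3.1) gives
$$n_z(r_1)\ll(r_1/r_2)^{g+1}n_z(r_2)\ll r_1^{g+1}/r_2\ll r_1^g/V.$$
If $\mu_{g+1}>r_1$ and $\mu_1>V$, it gives $n_z(r_1)\ll(r_1/V)^g\le r_1^g/V$.

For each remaining $z$, the lattice has a non-zero point $(u,b)$ of norm at most $V$. There are $O(V^{2g})$ possible points, and each has $b\neq0$. Let $\mathfrak e$ be the largest divisor of $\mathfrak q$ with $b\in\mathfrak e\Omega$. The point determines $z$ modulo $\mathfrak q/\mathfrak e$, and $N\mathfrak e\le(UV)^g$ by (4.1). So the number of remaining $z$ is $\ll U^gV^{3g}\le r_1^g/V$.

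Since $\sum\nu(z)\ll r_1^{2g}$ and $\nu(z)\ll r_1^g$, the three cases together give
$$\sum_z\nu(z)^2\ll r_1^{3g}/V=H_0^{3g}U^{-14g}.$$

By Lemma 4.2, $\sum f(z)^{2k}\ll H_0^gU$. By (4.2), $(H^g|\mathcal B|)^2\gg H_0^{4g}U^{-8g-4}$. The quotient in (4.3) is therefore $\ll U^{5-6g}\le U^{-1}$. ∎

**Proof of Proposition 4.1:** For $Y\le q^{1/2}/U$, use (3.4). For larger $Y$ we have $\psi(Y)=1$, and $H=Z(x)^{1/g}$ lies in $[H_0/U,H_0U]$.

Let $\mathcal E$ be the set of $x=(\mathfrak b,y)\in\mathcal X(Y)$ such that $T(\mathfrak{eb},y)>U$ for some $\mathfrak e\mid\mathfrak q$. By Lemma 3.1 and translation invariance, $\mathcal E$ has measure $\ll q^{o(1)}JU^{-g}\ll JU^{-1/2}$. By (3.3) and Lemma 3.1,
$$\int_{\mathcal E}S^2\,dx\ll JY^2\big(U^{-1/2}+Y^{-2/g}\big)\ll JY^2U^{-1/2}.$$
Outside $\mathcal E$ the lattice $\Omega_x^0$ satisfies (4.1), so $S(x)^2\ll Y^2U^{-1/k}=Y^2q^{-16\delta}$. The whole integral is thus $\ll JY^2q^{-16\delta}\le JYq^{1/2-8\delta}$. ∎

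## 5. Evaluation of the Main Term $R$

In this section and the next we assume the hypotheses of Theorem 2.2. In particular $M\ll Q^\delta$.

**Proposition 5.1.** *We have $R=P+O(Q^{-4\delta}\mathcal L^{2g+1})$ and $P\gg\mathcal L^{-g}$.*

**Lemma 5.2.** *On the line $\operatorname{Re}z=\frac12$ we have $\Lambda(z)\ll(D_FQ)^{1/2}Q^{-4\delta}\mathcal L^{2g+1}$.*

**Proof:** For $x=(\mathfrak b,y)$ put $t(x)=Q^{1/2}/Z(x)$ and
$$\theta(x)=\sum_{0\ne a\in\mathfrak b}\eta(a\mathfrak b^{-1})\prod_j|y_ja_j|e^{-\pi y_j^2a_j^2}.$$
Unfolding gives Hecke's formula $\Lambda(z)=2^{g-1}\int_{\mathcal X}\theta\,t^z\,dx$ for $\operatorname{Re}z>1$. By the functional equation,
$$\Lambda(z)=2^{g-1}\int_{t\ge1}\theta\,(t^z+t^{1-z})\,dx\qquad\text{for all }z.$$

Let $\mathfrak q$ be the odd part of $\mathfrak d$, so that $q\asymp Q$, and let $\mathfrak c=8\mathcal O_F$. The function $a\mapsto\eta(a\mathfrak b^{-1})\operatorname{sgn}N(a)$ is the Jacobi symbol modulo $\mathfrak q$ times a function on $\mathfrak b/\mathfrak{cb}$. Hence $\theta\ll S_{\mathfrak q,\mathfrak c}$. By Cauchy–Schwarz and Proposition 4.1, the shell with $Y=2^{-n}Q^{1/2}$, $n\geq1$, contributes
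$$\ll(Q^{1/2}/Y)^{1/2}\cdot JY^{1/2}Q^{1/4-4\delta}\psi(Y)^{1/2}=JQ^{1/2-4\delta}\psi(Y)^{1/2}.$$
The sum of $\psi(Y)^{1/2}$ over these shells is $O(\mathcal L)$. ∎

The next lemma explains why an exceptional zero does not spoil effectivity: it makes $L(1,\eta)$ small, but it makes $\ell$ correspondingly large.

**Lemma 5.3.** *We have $\ell\gg\mathcal L$ and $\ell\,L(1,\eta)\gg\mathcal L^{1-g}$.*

**Proof:** Let $\rho=\beta+i\gamma$ run over the zeros of $\Lambda$. For real $\sigma\geq1$, the Hadamard product gives
$$\frac{\Lambda'}{\Lambda}(\sigma)=\sum_\rho\operatorname{Re}\frac1{\sigma-\rho},$$
with all terms positive. For $1<\sigma\le2$, the Euler product shows that this equals $\frac12\log(D_FQ)+O(1/(\sigma-1))$.

By the symmetry $\rho\mapsto1-\bar\rho$, the zeros with $\beta\le\frac12$ carry at least half of $\sum(1+\gamma^2)^{-1}$. Each of them contributes at least $\frac12(1+\gamma^2)^{-1}$ to $\ell$. Thus
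$$\ell\ge\frac14\sum_\rho\frac1{1+\gamma^2}\ge\frac18\,\frac{\Lambda'}\Lambda(2)\gg\mathcal L.$$

Put $h=1/(4\mathcal L)$. By [St, Lemma 3], $\zeta_K$ has at most one zero with $|1-\rho|\le h$, and such a zero is real and simple. The same then holds for $\Lambda$. For every other zero and $1\le\sigma\le1+h$ we have $|1+h-\rho|\le2|\sigma-\rho|$, so
$$\operatorname{Re}\frac1{\sigma-\rho}\le4\operatorname{Re}\frac1{1+h-\rho}.$$
These zeros contribute at most $4h\frac{\Lambda'}\Lambda(1+h)\ll1$ to $\log(\Lambda(1+h)/\Lambda(1))$. An exceptional zero contributes $\log(1+h/(1-\beta))\le\log(1+h\ell)$. Since $h\ell\gg1$, we conclude that
$$h\ell\,L(1,\eta)\gg L(1+h,\eta)\ge\zeta(1+h)^{-g}\gg h^g.\qquad∎$$

**Proof of Proposition 5.1:** An ideal prime to $\mathfrak f$ and fixed by conjugation comes from $F$. So (2.2) gives
$$R=\frac{\pi^g}{(D_FQ)^{1/2}}\cdot\frac1{2\pi i}\int_{(1)}B_0^sE(1+2s)\Lambda(1+2s)\frac{ds}{s^2}.$$
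Move the contour to $\operatorname{Re}s=-\frac14$. The residue at $0$ is $P$. On the new line $B_0^sE(1+2s)\ll M^{-1/8+o(1)}\ll1$, and Lemma 5.2 gives the stated error.

For the lower bound, sum over the primes below $\mathfrak m$ to get
$$\Big|\frac{E'}E(1)\Big|\le\sum_{\mathfrak p}\frac{\log N\mathfrak p}{N\mathfrak p-1}\le\frac14\log M+O(1).$$
As $\log B_0=\frac12\log M+O(1)$, the last factor of $P$ is at least $2\ell-O(1)\ge\ell$. Also $E(1)\gg(\log\log16M)^{-g}\gg\mathcal L^{-1}$. Now apply Lemma 5.3. ∎

## 6. A Uniform Bound for the Remainder Term $C$

**Proposition 6.1.** *We have $C\ll Q^{-\delta}\mathcal L^{2g+2}$.*

**Proof:** Each coset of $\mathrm{Cl}(F)$ in $\mathcal A$ contains the class of $\mathfrak r^{-1}$ for some product $\mathfrak r$ of distinct ramified primes of $K$. There are therefore at most $Q^{o(1)}$ cosets. Fix one, and let $C_{\mathfrak r}$ be its contribution to $C$.

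*An integral formula.* Write $\alpha_1,\dots,\alpha_g$ for the images of $\alpha$ under $\Phi$. For $x=(\mathfrak b,y)$ now put $t(x)=B\|x\|^2N\mathfrak r$ and
$$\theta_{\mathfrak r}(x)=\sum_{\substack{\alpha\in\mathfrak{br}\\\bar\alpha\ne\pm\alpha}}\chi_0\big(\alpha(\mathfrak{br})^{-1}\big)\prod_j|y_j\alpha_j|e^{-2\pi|y_j\alpha_j|^2}.$$
By (2.1), the map $(\mathfrak b,\alpha)\mapsto\mathfrak a=\alpha(\mathfrak{br})^{-1}$ is a bijection from these pairs, taken modulo $F^\times$, to the integral ideals $\mathfrak a\neq\bar{\mathfrak a}$ in the coset. Unfolding on $\operatorname{Re}s=1$ gives
$$\int_{\mathcal X}\theta_{\mathfrak r}\,t^{s+1/2}dx=\frac{2B^{1/2}}{(4\pi)^g}\,B^sG(s)\sum_{\mathfrak a}\frac{\chi(\mathfrak a)}{N\mathfrak a^{1+s}}.$$
Consequently
$$C_{\mathfrak r}=\frac{(4\pi)^g}{2B^{1/2}}\int_{t\ge1}\theta_{\mathfrak r}\,t^{1/2}\log t\,dx.\tag{6.1}$$

*Splitting the lattice.* Write $K=F(\sqrt\Delta)$, and put
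$$\mathfrak r_+=\tfrac12(\mathfrak r\cap F),\qquad\mathfrak r_-=\tfrac12\big((\sqrt\Delta)^{-1}\mathfrak r\cap F\big).$$
Since $\mathfrak r=\bar{\mathfrak r}$, it lies between $\mathfrak r_+\oplus\mathfrak r_-\sqrt\Delta$ and twice that module. So each $\alpha\in\mathfrak{br}$ is $u+v\sqrt\Delta$ with $u\in\mathfrak{br}_+$ and $v\in\mathfrak{br}_-$. The condition $\bar\alpha\neq\pm\alpha$ means $uv\ne0$. The points
$$x_+=(\mathfrak{br}_+,y),\qquad x_-=(\mathfrak{br}_-,y|\Delta|^{1/2})$$
are translates of $x$ by fixed elements of $\mathcal X$.

Let $\mathfrak q_-$ be the product of the odd primes of $F$ below $\mathfrak r$, and $\mathfrak q_+$ the product of the other odd ramified primes. Their norms satisfy $q_+q_-\asymp Q$ and $q_-\asymp N\mathfrak r\asymp N\mathfrak r_+$. Hence
$$Z(x_+)^2\asymp\frac{B}{D_F\,t\,N\mathfrak r}\asymp\frac{q_+M^{1/2}}t.$$
The lattice $y\mathfrak{br}\subset\mathbb C^g$ has covolume $2^{-g}t/N\mathfrak f^{1/2}$, so $Z(x_+)Z(x_-)\asymp(QM)^{1/2}/t$. Together these give
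$$Z(x_\pm)\asymp(q_\pm/t)^{1/2}M^{1/4}.\tag{6.2}$$

*Splitting the character.* Choose $\alpha_0\in\mathfrak{br}$ generating $\mathfrak{br}$ locally at the primes of $\mathfrak f$. Up to a constant of modulus one, the summand of $\theta_{\mathfrak r}(x)$ is
$$\epsilon(\alpha/\alpha_0)\prod_jy_j\alpha_je^{-2\pi|y_j\alpha_j|^2}.$$
Regard the product as a function of $u'=yu$ and $v'=y|\Delta|^{1/2}v$. Then it and its gradient are $O(e^{-|u'|^2-|v'|^2})$.

Let $\mathfrak P$ be an odd ramified prime, lying over $\mathfrak p$. At $\mathfrak P$, both $u/\alpha_0$ and $v\sqrt\Delta/\alpha_0$ are integral, while $u$ has even valuation and $v\sqrt\Delta$ has odd valuation. If $\mathfrak p\mid\mathfrak q_+$, the valuation of $\alpha_0$ is even, so $\alpha/\alpha_0\equiv u/\alpha_0\pmod{\mathfrak P}$. The $\mathfrak P$-component of $\epsilon(\alpha/\alpha_0)$ is then the Legendre symbol of $u\in\mathfrak{br}_+/\mathfrak{pbr}_+$, up to a fixed sign. If $\mathfrak p\mid\mathfrak q_-$, it is likewise the Legendre symbol of $v$.

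Put $\mathfrak c=2(\mathfrak m\cap F)$. This ideal is prime to $\mathfrak q_+\mathfrak q_-$, and $N\mathfrak c\le2^gM$. The $\mathfrak m$-component of $\epsilon(\alpha/\alpha_0)$ and the condition $\alpha\in\mathfrak{br}$ depend only on $u$ modulo $\mathfrak{cbr}_+$ and $v$ modulo $\mathfrak{cbr}_-$.

Suppose that $q_+\ge q_-$; in the other case exchange the roles of $u$ and $v$. Summing over $u$ for each $v\neq0$, we find
$$\theta_{\mathfrak r}(x)\ll S_{\mathfrak q_+,\mathfrak c}(x_+)\,\Theta(x_-).$$

*The estimate.* On the set $4^n\le t<4^{n+1}$, the points $x_\pm$ range over shells $\mathcal X(Y_\pm)$ with $Y_\pm\asymp2^{-n}q_\pm^{1/2}M^{1/4}$, by (6.2). Since $q_+\gg Q^{1/2}$ and $M\ll q_+^{2\delta}$, Proposition 4.1 applies to $\mathfrak q_+$, $\mathfrak c$ and $Y_+$ for every $n\ge0$. With Cauchy–Schwarz and (3.4), it gives
$$\begin{aligned}\int_{4^n\le t<4^{n+1}}|\theta_{\mathfrak r}|\,dx&\ll J(Y_+Y_-)^{1/2}q_+^{1/4-4\delta}(1+Y_-)^{1/2}\psi(Y_+)^{1/2}\\&\ll2^{-n}JQ^{1/2-2\delta}M^{3/8}\psi(Y_+)^{1/2}.\end{aligned}$$
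Insert this in (6.1). We have $B^{1/2}\asymp(D_FQ)^{1/2}M^{1/4}$ and $\sum_n(n+1)\psi(Y_+)^{1/2}\ll\mathcal L^2$, so
$$C_{\mathfrak r}\ll Q^{-2\delta}M^{1/8}\mathcal L^{2g+2}.$$
Summing over the cosets proves the proposition, and with it Theorem 2.2. ∎

## 7. Galois Conjugates

Proposition 2.1 follows from the two lemmas of this section, applied to a member of the family with non-zero derivative. The first extends to CM fields a conjugacy theorem of Rohrlich [Ro1].

**Lemma 7.1.** *Assume (b). Then $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ permutes the CM types of $K$ transitively, and every $\chi\phi$ with $\phi\in\mathcal G$ is a Galois conjugate of $\chi$.*

**Proof:** Let $\tilde K\subset\mathbb C$ be the Galois closure of $K$. Suppose first that $p>3$ divides $D_K$ exactly once. Then $p$ is tamely ramified, and each inertia group above $p$ in $\mathrm{Gal}(\tilde K/\mathbb Q)$ is generated by a transposition of the embeddings of $K$. This transposition commutes with complex conjugation, so it has the form $(\sigma\ \bar\sigma)$. By transitivity on the embeddings, all $g$ such transpositions generate inertia groups above $p$. They act transitively on the CM types. In the quartic case the Galois group contains a $4$-cycle, which permutes the four CM types transitively.

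Let $K^*\subset\tilde K$ be the fixed field of the stabilizer of $\Phi$. It contains every $\alpha^\Phi$. Let $I$ be the group of fractional ideals prime to $\mathfrak f$.

*Claim. Suppose that $\mathfrak a\in I$ and $\chi(\mathfrak a)=\omega\beta$, where $\beta\in K^*$ and $\omega$ is a root of unity or $1\pm i$. Then the class of $\mathfrak a$ lies in $\mathcal A$, and $\omega^2\in K^*$.*

In the first case of (b), we may move $\mathfrak a$ within its class so that it is prime to $p$. Choose $m\geq1$ with $\mathfrak a^m=(\alpha)$ and $\omega^m\in\mathbb Q$. Then $\beta^m=r\alpha^\Phi$ with $r\in\mathbb Q^\times$. For a CM type $\Psi=\tau\Phi$, the number $\beta_\Psi=\tau\beta$ is well defined, and $\beta_\Psi^m=r\alpha^\Psi$. For $\sigma\in\Psi$, let $\Psi'$ be obtained by replacing $\sigma$ with $\bar\sigma$, and put $\gamma(\sigma,\Psi)=\beta_\Psi/\beta_{\Psi'}$. Then
$$\gamma(\sigma,\Psi)^m=\sigma(\alpha/\bar\alpha),\qquad\tau\gamma(\sigma,\Psi)=\gamma(\tau\sigma,\tau\Psi).\tag{7.1}$$

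We show that $\gamma(\sigma,\Psi)$ does not depend on $\Psi$. In the first case, let $\iota$ be one of the above transpositions that fixes $\sigma$. By (7.1), $\gamma(\sigma,\Psi)$ is a unit above $p$, and
$$\gamma(\sigma,\iota\Psi)/\gamma(\sigma,\Psi)=\iota\gamma(\sigma,\Psi)/\gamma(\sigma,\Psi)$$
is a root of unity in $\tilde K$. Since $\iota$ lies in an inertia group, this root of unity is $1$ modulo a prime above $p$, and so has $p$-power order. It equals $1$, because $p$ has ramification index $2<p-1$ in $\tilde K$. These $\iota$ connect all the types containing $\sigma$. In the quartic case, $\beta_\Psi\beta_{\bar\Psi}=|\beta_\Psi|^2$ is independent of $\Psi$. Thus
$$\beta_{\{\sigma,\sigma'\}}\beta_{\{\bar\sigma,\bar\sigma'\}}=\beta_{\{\sigma,\bar\sigma'\}}\beta_{\{\bar\sigma,\sigma'\}},$$
which is the required identity.

It now follows from (7.1) that $\gamma(\sigma,\Psi)=\sigma(\gamma)$ for a single $\gamma\in K$ with $\gamma^m=\alpha/\bar\alpha$. Hence $\gamma\bar\gamma=1$ and $(\gamma)=\mathfrak a/\bar{\mathfrak a}$. By Hilbert's Theorem 90, $\mathfrak a$ is equivalent to an ideal fixed by conjugation. Moreover $\mathfrak a^2=(\gamma)\mathfrak a\bar{\mathfrak a}$, so $\chi(\mathfrak a)^2=\pm\gamma^\Phi N\mathfrak a\in K^*$. This proves the claim.

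Kneser's theorem [Kn] states the following. Let $E_0$ be a number field, and let $\mathcal H\subset\bar{\mathbb Q}^\times$ be a group containing $E_0^\times$ with finite index. Suppose that every root of unity of odd prime order in $\mathcal H$ lies in $E_0$, and that $1\pm i\in\mathcal H$ implies $i\in E_0$. Then $[E_0(\mathcal H):E_0]=[\mathcal H:E_0^\times]$.

By the claim, this applies to $E_0=K^*$ and $\mathcal H=K^{*\times}\chi(I)$. So $\chi$ has exactly $[I:I_0]$ conjugates over $K^*$, where $I_0=\chi^{-1}(K^{*\times})$. Each is $\chi$ times a character of $I/I_0$, and therefore every character of $I/I_0$ occurs. The claim with $\omega=1$ shows that each $\phi\in\mathcal G$ is trivial on $I_0$. ∎

When $g$ is even, the Hilbert modular form attached to $\chi$ need not occur on a Shimura curve. To get around this we pair $\chi$ with an auxiliary character, a device used by Bertolini–Darmon–Prasanna [BDP] and Burungale–Disegni [BD]. We rely on two results.

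* **[FH, Theorem B].** A cuspidal representation of $\mathrm{GL}_2$ over $F$ with trivial central character and sign $+1$ has a quadratic twist with non-zero central value.
* **[YZZ, Theorem 1.2].** Let $\pi$ be cuspidal of parallel weight two over $F$. Let $\kappa$ be a Hecke character of $K$ of finite order, whose restriction to $F$ is inverse to the central character of $\pi$. If $L(s,\pi_K\otimes\kappa)$ has sign $-1$, then its central derivative is non-zero exactly when an associated Heegner point is non-torsion. The height formula holds for all embeddings of the coefficient field at once. So this non-vanishing is preserved when $(\pi,\kappa)$ is replaced by $(\pi^\tau,\kappa^\tau)$.

**Lemma 7.2.** *If $W(\chi)=W(\chi^\tau)=-1$ and $L'(1,\chi)\ne0$, then $L'(1,\chi^\tau)\ne0$.*

**Proof:** For a Hecke character $\mu$ of $K$, write $\mu^*(\mathfrak a)=\mu(\bar{\mathfrak a})$. Take a prime $\mathfrak l$ of $F$ that is inert in $K$ and prime to $\mathfrak f$. Since all units are real, a faithful character of $(\mathcal O_K/\mathfrak l)^\times/(\mathcal O_F/\mathfrak l)^\times$ gives rise to a Hecke character $\mu_0$ of finite order and conductor $\mathfrak l$. Then $\nu_0=\mu_0/\mu_0^*$ has conductor $\mathfrak l$, and $\nu_0(\mathfrak f)=1$. Its induction to $F$ is orthogonal, so $W(\nu_0)=1$ by [FQ]. The formula for root numbers with coprime conductors and (2.2) give
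$$W(\chi\nu_0)=W(\chi)W(\nu_0)\,\chi_0(\mathfrak l\mathcal O_K)\,\nu_0(\mathfrak f)=+1.$$
By [FH] there is a quadratic character $\kappa_0$ of $F$ such that $\nu=\nu_0\cdot(\kappa_0\circ N_{K/F})$ satisfies $L(1,\chi\nu)\ne0$.

We have $\nu^*=\nu^{-1}$. So $\operatorname{diag}(\nu,1)$ extends to a projective representation of $\mathrm{Gal}(\bar{\mathbb Q}/F)$ in which a complex conjugation exchanges the two coordinates. By Tate's theorem [Se, §6] it lifts to an Artin representation. Restricting the lift to $K$ shows that $\nu=\mu/\mu^*$ for some $\mu$ of finite order.

Let $\pi$ be the automorphic induction of $\chi\mu$. It has parallel weight two and central character $\mu|_F$. With the center placed at $s=1$,
$$L(s,\pi_K\otimes\mu^{-1})=L(s,\chi)L(s,\chi\nu).$$
This has a simple zero at $s=1$. By [YZZ], so does $L(s,\chi^\tau)L(s,\chi^\tau\nu^\tau)$. The first factor vanishes because of its sign, so its zero is simple. ∎

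## 8. Applications to Abelian Varieties

Let $\chi$ satisfy (1.1) and (1.2). By (2.2), the Hilbert newform $f_\chi$ with $L(s,f_\chi)=L(s,\chi)$ has parallel weight two and trivial central character. Suppose that $g$ is odd. Then there is an abelian variety $A_\chi$ over $F$ whose L-function is the product of those of the conjugates of $f_\chi$. Its dimension is the number of these conjugates.

Zhang [Zh, Theorem A] proved that if $L(s,f_\chi)$ has a simple zero at $s=1$, then $A_\chi(F)$ has rank $\dim A_\chi$ and the Shafarevich–Tate group of $A_\chi$ is finite. Theorem 2.3 therefore gives the following.

**Corollary 8.1.** *Let $g$ be odd, and let $K$ and $\chi$ be as in Theorem 1.1 or Theorem 2.3. Then $\operatorname{rank}_{\mathbb Z}A_\chi(F)=\dim A_\chi$, and the Shafarevich–Tate group of $A_\chi$ over $F$ is finite.*

The parity condition is inherited from Zhang's theorem. It plays no role in the non-vanishing results.

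**Proof of Corollary 1.2:** Evaluating $\eta$ on the ideal $(-1)$ gives $(-1)^g=\big(\frac{-1}p\big)$, so $g$ is odd. Condition (b) holds because $p\nmid D_F$. By the example in Section 2, each of the $2^g$ CM types carries $h_K/h_F$ canonical characters, all of sign $\big(\frac2p\big)=-1$.

The only ramified prime of $K/F$ differs from $(\sqrt\Delta)$ by an ideal of $F$. Hence $\mathcal A=\mathrm{Cl}(F)$, and Lemma 7.1 shows that all $2^gh_K/h_F$ canonical characters form one Galois orbit. They define a single isogeny class $A_K=A_\chi$. Two of them give the same newform exactly when they are equal or complex conjugate, so $\dim A_K=2^{g-1}h_K/h_F$. Now apply Corollary 8.1. ∎
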